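# Quasi-invariant Gaussian measures for periodic NLS in the full subcritical range, in dimensions at most three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu_s$ be the Gaussian measure with covariance $(1-\Delta)^{-s}$. We prove that $\mu_s$ is quasi-invariant under the defocusing energy-critical NLS on $\mathbb T^3$ for every $s>5/2$. This answers a question of Sun and Tzvetkov, who proved it for $s\ge10$. For the defocusing cubic NLS on $\mathbb T^2$ we obtain every $s>1$; the known range was $s>2$. Both results follow from one theorem: for any smooth gauge-invariant Hamiltonian nonlinearity, $d\le3$ and $s>\max(d/2,d-1)$, quasi-invariance holds for as long as the solution stays bounded. The proof starts from the Debussche–Tsutsumi formula for the density. It uses no modified energy and no exponential integrability of the flux.

## 1. Introduction

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ carry normalized Lebesgue measure. We consider
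$$i\partial_tu+\Delta u=F(u),\qquad F(z)=f(|z|^2)z,\qquad f\in C^\infty([0,\infty);\mathbb R).\tag{1.1}$$
Let $\mu_s$ be the law of $\sum_{k\in\mathbb Z^d}\langle k\rangle^{-s}g_ke^{ik\cdot x}$, where all the real and imaginary parts of the $g_k$ are independent standard Gaussians. Another normalization of the $g_k$ only changes $f$. The measure is *quasi-invariant* if its image under the flow is equivalent to it.

### Previous results

The study of this property for dispersive equations was initiated by Tzvetkov [Tz]. To my knowledge, the best results for defocusing power nonlinearities are the following.

- **On $\mathbb T^3$.** Sun and Tzvetkov [ST1] proved quasi-invariance for the quintic equation when $s\ge10$. They left open the natural subcritical range $s>5/2$, in which $\mu_s$ lives on the energy space. They also asked about the supercritical range $s<5/2$.
- **On $\mathbb T^2$.** Sun–Tzvetkov [ST2] and Tolomeo–Visciglia [TV] proved it for $s>2$, with local $L^p$ bounds on the density.
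- **On $\mathbb T$.** Forlano and Seong [FS] treated the cubic equation for $s>1/2$. Knezevitch [K] treated the quintic equation for $s>9/10$.

In higher dimensions Coe [C] found a dimensional obstruction to quasi-invariance, already present for the energy-critical equation on $\mathbb T^4$.

### Results

Throughout, $d\in\{1,2,3\}$ and
$$s_1=\tfrac12,\qquad s_2=1,\qquad s_3=2.$$
We regard $L^2$ as a real Hilbert space with $(u,v)=\operatorname{Re}\int u\bar v$, and we identify symbols with Fourier multipliers.

A *bounded solution* on a compact interval $I$ is a function in $C(I;L^2)\cap L^\infty(I\times\mathbb T^d)$ satisfying Duhamel's formula. Bounded solutions are unique, by Gronwall's inequality in $L^2$. Let $\mathcal X_t$ be the set of data that have a bounded solution between times $0$ and $t$. The flow is a bijection $\Phi_t:\mathcal X_t\to\mathcal X_{-t}$ with inverse $\Phi_{-t}$.

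Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The letters $K,L,M,N$ denote dyadic integers. Put
$$p_1(\xi)=\chi(|\xi|),\qquad p_N(\xi)=\chi(|\xi|/N)-\chi(2|\xi|/N)\quad(N\ge2),\qquad a_N=\langle\xi\rangle^{2s}p_N .$$
For $u_0\in\mathcal X_t$ with solution $u$, define the flux
$$Q_{t,N}(u_0)=\int_0^t\operatorname{Im}\int_{\mathbb T^d}F(u)\,\overline{a_Nu}\,dx\,dt'=\tfrac12\big[(a_Nu(t),u(t))-(a_Nu_0,u_0)\big].\tag{1.2}$$

**Theorem 1.** *Let $s>s_d$, and let $f$ be any smooth real function.*

*(a) $\mu_s(\mathcal X_t)\to1$ as $t\to0$.*

*(b) For every $t\in\mathbb R$, the series $Q_t=\sum_NQ_{t,N}$ converges absolutely $\mu_s$-almost everywhere on $\mathcal X_t$, and*
$$\mu_s(\Phi_t(S))=\int_Se^{-Q_t}\,d\mu_s\qquad\text{for every Borel set }S\subset\mathcal X_t.\tag{1.3}$$
*In particular, $(\Phi_t)_*(\mu_s|_{\mathcal X_t})$ is equivalent to $\mu_s|_{\mathcal X_{-t}}$, with density $e^{-Q_{-t}}$.*

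In the subcritical range, boundedness is automatic.

**Theorem 2.** *Let $F(z)=\lambda|z|^{2m}z$ with $\lambda\in\mathbb R$ and $m\ge1$ an integer. Let $r>\max(0,\frac d2-\frac1m)$ and $s>r+\frac d2$, so that $s>s_d$. For $\mu_s$-almost every datum, the maximal $H^r$ solution is bounded on every compact subinterval of its lifespan. Hence, if the equation is globally well posed in $H^r$, then*
$$(\Phi_t)_*\mu_s=e^{-Q_{-t}}\mu_s\qquad\text{for all }t\in\mathbb R.$$

The defocusing quintic equation is globally well posed in $H^r(\mathbb T^3)$ for $r\ge1$ [IP]. The defocusing cubic equation is globally well posed in $H^r(\mathbb T^3)$ for $r\ge1$ [B], and in $H^r(\mathbb T^2)$ for $r>0$ [HK]. This gives the following.

**Corollary 3.** *The measure $\mu_s$ is quasi-invariant for all times under*

1. *the defocusing quintic and cubic NLS on $\mathbb T^3$, for every $s>5/2$;*
2. *the defocusing cubic NLS on $\mathbb T^2$, for every $s>1$.*

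Item 1 settles the subcritical question of [ST1]. Item 2 covers every $s$ for which $\mu_s$ lives on $L^2(\mathbb T^2)$. Theorem 1 also answers the supercritical question of [ST1] for $2<s<5/2$, but only during the lifespan of the bounded solution.

For the quintic equation on $\mathbb T$ we obtain every $s>1/2$ during the lifespan. The recent global theories of [Do] ($r>1/3$) and [SY] ($r>0$, small mass) make this global, in their settings, for $s>5/6$ and $s>1/2$ respectively.

We do not prove $L^p$ bounds on the density for $p>1$, global existence in supercritical cases, or anything for $d=3$ and $s\le2$. For power nonlinearities, almost sure local existence as such is known [NS, DNY2].

### Method

Debussche and Tsutsumi [DT] wrote the density as the exponential of the $H^s$ flux along the trajectory. They then used the oscillation in time to estimate that flux. We follow this idea. Deterministic estimates of the flux do not reach our range, and we add three ingredients.

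1. It suffices that the flux converge *in probability*. Fatou's lemma in both time directions then gives (1.3). This is in the spirit of Le Cam's first lemma.
2. To study frequency $N$, we condition on the frequencies below $N^{1-\delta}$. Translation invariance forces conditional expectations to have almost no content at frequency $N$. Gaussian concentration controls the fluctuations.
3. The Gaussian Poincaré inequality reduces the flux to Hilbert–Schmidt bounds for the linearized flow. The dangerous traces cancel because that flow is symplectic.

Comparing high frequencies with a linear flow driven by low frequencies is an idea of Bringmann [Br] and Deng–Nahmod–Yue [DNY1]. Our trace cancellations play the role of the cancellation between pairings found in [ST1].

## 2. Conditioning on low frequencies

### Setting for Sections 2–4

Let $\Pi_\varrho$ be the projection onto frequencies $|k|\le\varrho$, and let $S_\varrho=\chi(|D|/\varrho)$. The operators $S_\varrho$ are bounded on $L^\infty$ by a constant $C_0\ge1$ independent of $\varrho$. Write $\tau_yv=v(\cdot+y)$. Fix $s>s_d$ and a number $\sigma$ with
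$$0\le s_d-\tfrac d2<\sigma<\min(1,s-\tfrac d2).$$

In Sections 2–4, **$f$ is compactly supported** and $t\in[0,T]$. We work on the finite-dimensional space $\mathcal E=\Pi_ML^2$ with the flow $\Phi^M_t$ of
$$i\partial_tu+\Delta u=\Pi_MF(u).$$
The datum $u_0$ has law $(\Pi_M)_*\mu_s$, and $u(t)=\Phi_t^Mu_0$. **All constants are independent of $M$.** They may depend on $d,s,f$ and an upper bound for $T$. A quantity is $O(K^{-\infty})$, or *negligible*, if it is $O(K^{-n})$ for every $n$.

The flow is Hamiltonian, conserves the $L^2$ norm and commutes with translations. Since $F$ is globally Lipschitz, $F(0)=0$ and $0<\sigma<1$, we have $\|F(v)\|_{H^\sigma}\lesssim\|v\|_{H^\sigma}$. Duhamel's formula and Gronwall's inequality give
$$\|\Phi^M_tv-\Phi^M_tv'\|_2\lesssim\|v-v'\|_2,\qquad\|u(t)-u(t')\|_2\lesssim|t-t'|^{\sigma/2}\|u_0\|_{H^\sigma}.\tag{2.1}$$
All moments of $\|u_0\|_{H^\sigma}$ are bounded. Put
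$$\Omega_A=\{\|u\|_{L^\infty([0,T]\times\mathbb T^d)}\le A\}.$$

We use three standard facts about a standard Gaussian vector $w$ and smooth Lipschitz maps $h$ [Bog].

- **(G1)** If $h$ is real and $\ell$-Lipschitz, then $\mathbb P(|h-\mathbb Eh|>x)\le2e^{-x^2/2\ell^2}$.
- **(G2)** If $h$ is vector-valued, then $\mathbb E|h-\mathbb Eh|^2\le\mathbb E\|\nabla h\|_{HS}^2$.
- **(G3)** If $h$ is a vector field, then $\mathbb E|(w,h)-\operatorname{div}h|^2\le\mathbb E|h|^2+\mathbb E\|\nabla h\|^2_{HS}$.

Let $\mathbb E_L$ denote conditional expectation given $\Pi_Lu_0$.

### Translating dyadic blocks

Split $\mathbb Z^d$ into the blocks $\{|k|\le1\}$ (for $L=1$) and $\{L/2<|k|\le L\}$ (for $L\ge2$). Let $\Gamma$ be the group of sequences $\gamma=(y_L)_L$ in $\mathbb T^d$. It acts on $\mathcal E$ by translating the $L$-th block by $y_L$. This action preserves the law of $u_0$ and all Sobolev norms. Let $\Gamma_K$ be the subgroup on which all the $y_L$ with $L\le K$ coincide.

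Put $u^\gamma(t)=\Phi^M_t(\gamma u_0)$ and $\mathfrak m_L(t,\varphi)=\mathbb E\,\Phi^M_t(\varphi+(1-\Pi_L)u_0)$. Then
$$\mathbb E_Lu^\gamma(t)=\mathfrak m_L(t,\gamma\Pi_Lu_0),\qquad\mathfrak m_L(t,\tau_y\varphi)=\tau_y\mathfrak m_L(t,\varphi).\tag{2.2}$$

Fix $\nu\in(0,1)$ with $(1+\nu)\frac d2-s\le-2\nu$, and write $L^+=L^{1+\nu}$. Let $G_K$ be the event that, for every $L\ge K$,
$$\|u_0\|_{H^\sigma}\le L\quad\text{and}\quad\sup_{t\le T,\ \gamma\in\Gamma}\|S_{8L^+}(u^\gamma-\mathbb E_Lu^\gamma)(t)\|_\infty\le L^{-\nu}.\tag{2.3}$$
This event is $\Gamma$-invariant. For $\varrho\le4L^+$ we have $S_\varrho=S_\varrho S_{8L^+}$. So (2.3) also holds with $S_\varrho$ in place of $S_{8L^+}$, up to a factor $C_0$.

**Lemma 4.** $\mathbb P(G_K^c)=O(K^{-\infty})$.

*Proof.* Fix $L$. The first condition in (2.3) fails with probability $O(L^{-\infty})$. Let
$$X(t,\gamma,x)=S_{8L^+}(u^\gamma-\mathbb E_Lu^\gamma)(t,x).$$
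Given $\Pi_Lu_0$, this is a centered function of the $g_k$ with $|k|>L$. By (2.1) and Bernstein's inequality, its Lipschitz constant is $\lesssim(L^+)^{d/2}L^{-s}\le L^{-2\nu}$. By (G1),
$$\mathbb P\big(|X(t,\gamma,x)|>\tfrac12L^{-\nu}\big)\le4e^{-cL^{2\nu}}.$$

Now suppose $\|u_0\|_{H^\sigma}\le L$. By the equation and Bernstein's inequality, $X$ is $O(L^C)$-Lipschitz in $(t,x)$. By (2.1), for any $\varrho\ge1$,
$$|X(t,\gamma,x)-X(t,\gamma',x)|\lesssim L^{d}\|\gamma u_0-\gamma'u_0\|_2\lesssim L^{d+1}\Big(\varrho\max_{L'\le\varrho}|y_{L'}-y'_{L'}|+\varrho^{-\sigma}\Big).$$
Take $\varrho$ to be a large fixed power of $L$. Then only $O(\log L)$ components of $\gamma$ matter. For large $L$ there is therefore a deterministic set of $e^{O(\log^2L)}$ points $(t,\gamma,x)$ on which the maximum of $|X|$ is within $\frac12L^{-\nu}$ of its supremum. Take a union bound over these points and sum over $L\ge K$. ∎

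**Lemma 5.** *For $v\in\mathcal E$, put*
$$Y(t,y,x)=\Phi^M_t\big(\tau_y\Pi_Lv+(1-\Pi_L)v\big)(x).$$
*Suppose $|Y|\le B$ on $[0,t]\times\mathbb T^{2d}$. Then, for every smooth $H:\mathbb C\to\mathbb C$ and every integer $n\ge1$,*
$$\|H(Y(t))\|_{L^2_xH^n_y}\lesssim_{B,n,H}L^n(1+\|v\|_2).$$
*For $t=0$ and $H(z)=z$, no bound on $Y$ is needed.*

*Proof.* The last assertion is immediate. For each $x$, apply in the variable $y$ the Moser estimate [Ta, Ch. 13]
$$\|H(h)\|_{H^n}\lesssim_{B,n,H}1+\|h\|_{H^n}\qquad(\|h\|_\infty\le B).$$
The operators $e^{it\Delta}$ and $\Pi_M$ act in $x$ and are contractions of $L^2_xH^n_y$. Duhamel's formula, the Moser estimate for $F$ and Gronwall's inequality give the bound for $Y$ itself. One more use of the Moser estimate gives it for $H(Y)$. ∎

Define
$$\Lambda_{K,B}=\Big\{\sup_{t\le T}\|S_{K^+}\mathbb E_Ku(t)\|_\infty\le B\Big\}.$$
This event depends only on $\Pi_Ku_0$, and it is $\Gamma_K$-invariant by (2.2). The next lemma shows that boundedness of the solution is essentially decided by the low frequencies.

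**Lemma 6.** *Let $B\ge1$. There is $K_0(B)$ such that the following hold for $K\ge K_0(B)$.*

*(i) $G_K\cap\{\sup_{t\le T}\|S_{K^+}u(t)\|_\infty\le B-1\}\subset\Lambda_{K,B}$.*

*(ii) On $G_K\cap\Lambda_{K,B}$, we have $\|u^\gamma(t)\|_\infty\le B+1$ for all $t\le T$ and $\gamma\in\Gamma_K$.*

*Proof.* Part (i) follows from (2.3).

For (ii), let $\gamma\in\Gamma_K$. By (2.2), $\mathbb E_Ku^\gamma$ is a translate of $\mathbb E_Ku$. Hence
$$\|S_{K^+}u^\gamma(t)\|_\infty\le B+C_0K^{-\nu}.\tag{2.4}$$
Put $D_L=S_{(2L)^+}-S_{L^+}$, so that $1=S_{K^+}+\sum_{L\ge K}D_L$. The function $\mathfrak b(t)=\max_{\gamma\in\Gamma_K}\|u^\gamma(t)\|_\infty$ is continuous, because $\mathcal E$ is finite-dimensional.

Suppose that either $t=0$, or $\mathfrak b\le B+2$ on $[0,t]$. We claim that
$$\|D_Lu^\gamma(t)\|_\infty\lesssim_BL^{-\nu}\qquad(L\ge K,\ \gamma\in\Gamma_K).\tag{2.5}$$
Define $Y$ as in Lemma 5, with $v=\gamma u_0$. All the data involved lie in $\Gamma_Ku_0$, so Lemma 5 applies. Let $h=D_L\mathbb E_Lu^\gamma(t)$. By (2.2) and (2.3),
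$$\sup_{x,y}|D_L^xY(t,y,x)-h(x+y)|\le2C_0L^{-\nu},\tag{2.6}$$
where a superscript indicates the variable in which an operator acts.

The function $h$ has frequencies at least $L^+$. So $1-S^y_{L^+/2}$ leaves $h(x+y)$ unchanged. On the other hand, Cauchy–Schwarz on the Fourier side and Lemma 5 give
$$\|(1-S^y_{L^+/2})D^x_LY(t)\|_{L^\infty_{x,y}}\lesssim(L^+)^{d-n}\|Y(t)\|_{L^2_xH^n_y}\lesssim_BL^{(1+\nu)d+1-\nu n}.$$
For a large fixed $n$ this is $O_B(L^{-\nu})$. Applying $1-S^y_{L^+/2}$ to the difference in (2.6), we get $\|h\|_\infty\lesssim_BL^{-\nu}$. Then (2.6) at $y=0$ gives (2.5).

Summing (2.4) and (2.5) gives $\mathfrak b(t)\le B+C_BK^{-\nu}\le B+1$ for large $K$. A continuity argument finishes the proof. ∎

In particular,
$$\mathbb P(\Omega_A\setminus\Lambda_{K,C_0A+1})=O(K^{-\infty}),\qquad\mathbb P(\Lambda_{K,B}\setminus\Omega_{B+1})=O(K^{-\infty}).\tag{2.7}$$

**Lemma 7.** *Let $H:\mathbb C\to\mathbb C$ be smooth and globally Lipschitz, and put $Z=H(u(t))$. For fixed $A,B\ge1$ and $\varepsilon>0$, uniformly in $t\le T$ and $k\in\mathbb Z^d$,*
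$$\mathbb E_K|\widehat Z(k)-\mathbb E_K\widehat Z(k)|^2\lesssim K^{-2s},\tag{2.8}$$
$$\mathbb E\big[\mathbf 1_{\Lambda_{K,B}}\|(1-\Pi_{K^{1+\varepsilon}})\mathbb E_KZ\|_2^2\big]=O(K^{-\infty}),\tag{2.9}$$
$$\mathbb E\big[\mathbf 1_{\Omega_A}|\widehat Z(k)|^2\big]\lesssim\langle k\rangle^{-2s+\varepsilon}.\tag{2.10}$$

*Proof.* By (2.1), $\widehat Z(k)$ is an $O(K^{-s})$-Lipschitz function of the Gaussians with frequencies above $K$. So (G2) gives (2.8).

For (2.9), the contribution of $\mathbf 1_{G_K^c}Z$ is negligible, by Lemma 4 and the moment bounds for $\|Z\|_2$. Let $S=G_K\cap\Lambda_{K,B}$ and $h=\mathbb E_K[\mathbf 1_SZ]$. Translating only the frequencies above $K$ preserves both $S$ and the conditional law. Therefore
$$h(x+y)=\mathbb E_K\big[\mathbf 1_S\,H(Y(t,y,x))\big],$$
where $Y$ is as in Lemma 5 with $v=u_0$ and $L=K$. On $S$ we have $|Y|\le B+1$ by Lemma 6, and $\|u_0\|_2\le K$. Lemma 5 gives $\|h\|_{H^n}\lesssim K^{n+1}$. Thus $\|(1-\Pi_{K^{1+\varepsilon}})h\|_2\lesssim K^{1-\varepsilon n}$ for every $n$, which proves (2.9).

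For (2.10) we may assume $|k|$ is large. Choose $K$ with $K^{1+\varepsilon'}<|k|\le(2K)^{1+\varepsilon'}$. By (2.7)–(2.9), the left side of (2.10) is $O(K^{-2s})$. Take $\varepsilon'$ small. ∎

## 3. Linear tools

A real-linear operator $X$ on $\mathcal E$ has *entries* $(\alpha,\beta)$, defined by
$$\widehat{Xh}(\xi)=\sum_\eta\Big(\alpha(\xi,\eta)\hat h(\eta)+\beta(\xi,\eta)\overline{\hat h(\eta)}\Big).$$
Adjoints, traces and Hilbert–Schmidt norms are taken over $\mathbb R$. Thus $\|X\|_{HS}^2=2\sum(|\alpha|^2+|\beta|^2)$. The operator $\widetilde X=iXi^{-1}$ has entries $(\alpha,-\beta)$.

A *potential* is a pair $(V,W)$ of continuous functions on $[0,T]\times\mathbb T^d$, bounded by a fixed constant, with $V$ real. Its *propagator* $U(t,t')$ is the solution operator on $\mathcal E$ of
$$\partial_th=i\Delta h+\mathcal V(t)h,\qquad\mathcal Vh=-i\Pi_M(Vh+W\bar h).$$
It has operator norm $O(1)$. The generator is $i$ times a symmetric operator, so differentiation in time shows that $U^*iU=i$. Equivalently,
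$$U^*\widetilde U=\widetilde UU^*=I.\tag{3.1}$$
Taking the trace over a single Fourier mode, we find that the entries of $U$ satisfy
$$\sum_\xi(|\alpha|^2-|\beta|^2)(\xi,\eta)=1,\qquad\sum_\eta(|\alpha|^2-|\beta|^2)(\xi,\eta)=1.\tag{3.2}$$

For a function $Z$ on $[0,T]\times\mathbb T^d$ and $\omega\in\mathbb Z$, put
$$Z^t(\omega,k)=\int_0^te^{i\omega t'}\widehat Z(t',k)\,dt'.$$
Bessel's inequality gives
$$\sum_\omega|Z^t(\omega,k)|^2\lesssim\int_0^T|\widehat Z(t',k)|^2dt'.\tag{3.3}$$

Suppose also that $\|Z(t)\|_2\le\mathsf h$ and $\|Z(t)-Z(t')\|_2\le\mathsf h|t-t'|^{\sigma/2}$ for all $t,t'$. Then, for $\varrho\ge1$,
$$\sum_{|\omega|\ge\varrho}\sum_k|Z^t(\omega,k)|^2\lesssim\mathsf h^2\varrho^{-\sigma},\qquad\sum_{|\omega|\le\varrho}\sum_k\omega^2|Z^t(\omega,k)|^2\lesssim\mathsf h^2\varrho^{2-\sigma}.\tag{3.4}$$
Indeed, the difference between $\mathbf 1_{[0,t]}Z$ and its time translate by $1/\varrho$ has squared $L^2_{t,x}$ norm $O(\mathsf h^2\varrho^{-\sigma})$. Also $|e^{i\omega/\varrho}-1|\gtrsim1$ for $\varrho\le|\omega|\le2\varrho$. Bessel's inequality and dyadic summation give both bounds.

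The next lemma is where the oscillation in time is used.

**Lemma 8.** *Let $U_1,U_2$ be propagators. Let $\mathcal B(t)$ have entries*
$$\big(c_1(\xi,\eta)\widehat Z_1(t,\xi-\eta),\ c_2(\xi,\eta)\widehat Z_2(t,\xi+\eta)\big),$$
*with $Z_1,Z_2$ continuous. Then*
$$\Big\|\int_0^TU_1(T,t)\mathcal B(t)U_2(t,0)\,dt\Big\|_{HS}^2\lesssim\sup_{t\le T}\sum_{\xi,\eta}\Big(|c_1Z_1^t(|\xi|^2-|\eta|^2,\xi-\eta)|^2+|c_2Z_2^t(|\xi|^2+|\eta|^2,\xi+\eta)|^2\Big).$$

*Proof.* Put $\mathcal I(t)=\int_0^te^{-it'\Delta}\mathcal B(t')e^{it'\Delta}dt'$. The sum on the right equals $\frac12\|\mathcal I(t)\|^2_{HS}$. The integrand on the left is $A_1\mathcal I'A_2$, where $A_1(t)=U_1(T,t)e^{it\Delta}$ and $A_2(t)=e^{-it\Delta}U_2(t,0)$. The operators $A_j$ and $A_j'$ have norm $O(1)$. Integrate by parts. ∎

Define
$$n_N^\pm(k)=\max_{\omega}\#\{\xi\in\mathbb Z^d:\ |\xi|\le8N,\ |\xi|^2\pm|\xi-k|^2=\omega\},\qquad n_N=n_N^++n_N^-.$$
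Write $\gcd(k)$ for the greatest common divisor of the coordinates of $k$. Note that $2s_d=d-2+\max(d,2)$.

**Lemma 9.** *Let $\varepsilon>0$. For $|k|\le N$,*
$$n_N^+(k)\lesssim N^{2s_d-d+\varepsilon},\qquad n_N^-(k)\lesssim N^{d-1}\frac{\gcd(k)}{|k|}\quad(k\ne0).$$
*Moreover,*
$$\sum_{0<|k|\le L}\gcd(k)\lesssim L^{\max(d,2)+\varepsilon},\qquad\sum_{|k|\le N}n_N(k)\lesssim N^{2s_d+\varepsilon}.$$

*Proof.* The equation with the plus sign fixes $|2\xi-k|^2$. For $d=1$ it has at most two solutions. For $d\ge2$, fix $d-2$ coordinates and use the divisor bound for sums of two squares.

The equation with the minus sign fixes $\xi\cdot q$, where $q=k/\gcd(k)$. The case $d=1$ is trivial. Otherwise, assume $q_1$ is the coordinate of largest modulus. Then $\xi$ is determined by $(\xi_2,\dots,\xi_d)$, and $\sum_{j\ge2}q_j\xi_j$ is prescribed modulo $q_1$. Since $q$ is primitive, this linear form maps onto $\mathbb Z/q_1\mathbb Z$. So a fraction $1/|q_1|$ of each cube of side $|q_1|\le N$ is admissible. This gives $O(N^{d-1}/|q|)$ solutions.

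Next, $\sum_{0<|k|\le L}\gcd(k)\lesssim\sum_{j\le L}j(L/j)^d\lesssim L^{\max(d,2)+\varepsilon}$. The last bound follows by dyadic summation, together with $n_N^-(0)\lesssim N^d\le N^{2s_d}$. ∎

## 4. The flux at frequency $N$

For the Galerkin solution, let
$$Q^M_N=\tfrac12\big[(a_Nu(T),u(T))-(a_Nu_0,u_0)\big].$$

**Proposition 10.** *There is $c=c(d,s)>0$ such that, for every $A\ge1$ and uniformly in $M$,*
$$\mathbb P\big(\Omega_A\cap\{|Q_N^M|>N^{-c}\}\big)\lesssim_AN^{-c}.$$

The proof occupies this section. Let $\delta\in(0,1)$ be small; it is chosen at the end. Let $K$ be the largest dyadic integer not exceeding $N^{1-\delta}$, and put
$$\varrho_0=N^{1-\delta/2}\ge K^{1+\delta/2},\qquad\kappa=(N/K)^{2s}\lesssim N^{2s\delta},\qquad B=C_0A+1,\qquad\Lambda=\Lambda_{K,B}.$$
We may assume $N$ is large, so that $K<N/4$ and $2\varrho_0\le N$. Implicit constants may depend on $A$ and $\delta$.

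The derivative $J=D\Phi_T^M(u_0)$ is the propagator $J(T,0)$ of the potential
$$V=f(|u|^2)+|u|^2f'(|u|^2),\qquad W=u^2f'(|u|^2).$$
Lemma 7 applies to $u$, $V$ and $W$. Let $U(t,t')$ be the propagator of the potential
$$V^\flat=S_{\varrho_0}\mathbb E_KV,\qquad W^\flat=S_{\varrho_0}\mathbb E_KW.$$
It depends only on $\Pi_Ku_0$. Write $U=U(T,0)$, let $(\alpha,\beta)$ be its entries, and put $R=J-U$.

**Localization.** Expand $U(t,t')$ in its Dyson series around the free flow. The $n$-th term has norm at most $C^n/n!$, and its entries vanish unless $\big||\xi|-|\eta|\big|\le2n\varrho_0$. The terms with $n\ge N/(16\varrho_0)$ have total norm $O(N^{-\infty})$. Since $\Pi_{2N}$ has rank $O(N^d)$, it follows that
$$\sum_{\substack{\min(|\xi|,|\eta|)\le2N\\ ||\xi|-|\eta||>N/8}}(|\alpha|^2+|\beta|^2)=O(N^{-\infty}).\tag{4.1}$$
This bound is deterministic, and it holds for every $U(t,t')$.

The remaining entries are measured by
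$$\mathcal D=\sum_{N/4\le|\xi|,|\eta|\le4N}\Big(\frac{(|\xi|^2-|\eta|^2)^2}{N^4}|\alpha(\xi,\eta)|^2+|\beta(\xi,\eta)|^2\Big).$$

### Two Hilbert–Schmidt estimates

**Lemma 11.** *There is $c_0>0$, depending on $d,s,\sigma$ but not on $\delta$, such that*
$$\mathbb E\big[\mathbf 1_\Lambda\|\Pi_{2N}R\|_{HS}^2\big]\lesssim\kappa N^{-c_0},\qquad\mathbb E[\mathbf 1_\Lambda\mathcal D]\lesssim N^{-c_0}.$$

*Proof.* Fix $\varepsilon>0$ with $2s_d-2s+2\varepsilon<0$ and $2s_d-d-2\sigma+\varepsilon<0$.

*The first estimate.* By Duhamel's formula,
$$R=\int_0^TU(T,t)(\mathcal V-\mathcal V^\flat)(t)J(t,0)\,dt.$$
By (4.1), $\|\Pi_{2N}U(T,t)(1-\Pi_{8N})\|_{HS}$ is negligible. Apply Lemma 8 to $\mathcal B=\Pi_{8N}(\mathcal V-\mathcal V^\flat)$, and then use (3.3). With $Z_1=V-V^\flat$ and $Z_2=W-W^\flat$, we obtain
$$\|\Pi_{2N}R\|_{HS}^2\lesssim\sum_kn_N(k)\int_0^T\big(|\widehat Z_1(t,k)|^2+|\widehat Z_2(t,k)|^2\big)dt+O(N^{-\infty}).$$
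We treat $Z_1$; the argument for $Z_2$ is the same.

For $|k|\le N$, write $Z_1=(V-\mathbb E_KV)+(1-S_{\varrho_0})\mathbb E_KV$. By (2.8) and Lemma 9, the expected contribution of the first part is
$$\lesssim K^{-2s}N^{2s_d+\varepsilon}=\kappa N^{2s_d-2s+\varepsilon}.$$
By (2.9), the expected contribution of the second part on $\Lambda$ is negligible.

For $|k|>N$ we have $\widehat Z_1=\widehat V$. The event $\Lambda\setminus\Omega_{B+1}$ contributes negligibly, by (2.7) and the bounds $n_N\lesssim N^d$ and $\|V\|_2\lesssim1$. On $\Omega_{B+1}$, use (2.10), and use $n_N\le n_L$ on the shell $L/2<|k|\le L$. The total is
$$\lesssim\sum_{L>N}L^{2s_d-2s+2\varepsilon}\lesssim N^{2s_d-2s+2\varepsilon}.$$

*The second estimate.* Choose a smooth $\vartheta\ge0$ supported in $[1/64,25]$, with $\vartheta(\ell)=\ell$ on $[1/16,16]$. Put $\theta(\xi)=\vartheta(|\xi|^2/N^2)$. The commutator $[i\theta,U]$ has entries
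$$\big(i(\theta(\xi)-\theta(\eta))\alpha,\ i(\theta(\xi)+\theta(\eta))\beta\big).$$
Hence $\mathcal D\lesssim\|[i\theta,U]\|_{HS}^2$. Since $i\theta$ commutes with $i\Delta$,
$$[i\theta,U]=\int_0^TU(T,t)[i\theta,\mathcal V^\flat(t)]U(t,0)\,dt.$$
We apply Lemma 8 with $Z_1=V^\flat$, $Z_2=W^\flat$, $c_1=\theta(\xi)-\theta(\eta)$ and $c_2=\theta(\xi)+\theta(\eta)$.

In each nonzero term, the spatial frequency $k=\xi\mp\eta$ satisfies $|k|\le2\varrho_0\le N$. One of $|\xi|,|\eta|$ lies in $[N/8,5N]$, so both are at most $8N$. By (2.1), the bounds (3.4) hold for $V^\flat$ and $W^\flat$ with $\mathsf h=C(1+\mathbb E_K\|u_0\|_{H^\sigma})$, and $\mathbb E\mathsf h^2\lesssim1$. The bounds below are uniform in the time $t$ of Lemma 8.

In the $c_2$ terms, $\omega=|\xi|^2+|\eta|^2\ge N^2/64$. By Lemma 9 and (3.4), their sum is
$$\lesssim\mathsf h^2N^{2s_d-d+\varepsilon-2\sigma}.$$

In the nonzero $c_1$ terms, $k\ne0$. With $\omega=|\xi|^2-|\eta|^2$, we have $|c_1|\lesssim|\omega|/N^2$ and $|\omega|\le16N|k|$. By Lemma 9 and (3.4), the terms with $|k|\le N^{\sigma/4}$ have sum
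$$\lesssim\mathsf h^2N^{d-1}N^{-4}N^{(1+\sigma/4)(2-\sigma)}\le\mathsf h^2N^{d-3-\sigma/2}\le\mathsf h^2N^{-\sigma/2}.$$
Here we used $d\le3$. By Lemma 9 and (3.3), the other $c_1$ terms have sum
$$\lesssim N^{d-3}\sum_{N^{\sigma/4}<|k|\le N}\gcd(k)\,|k|\int_0^T|\widehat{V^\flat}(t,k)|^2dt.$$
By Jensen's inequality, $\mathbb E[\mathbf 1_\Lambda|\widehat{V^\flat}(t,k)|^2]\le\mathbb E[\mathbf 1_\Lambda|\widehat V(t,k)|^2]$. As before, $\Lambda\setminus\Omega_{B+1}$ contributes negligibly. By (2.10) and Lemma 9, the shell $|k|\sim L\le N$ then has expected contribution
$$\lesssim N^{d-3}L^{1+\max(d,2)-2s+2\varepsilon}\le L^{2s_d-2s+2\varepsilon}.$$
The sum over $L\ge N^{\sigma/4}$ is a negative power of $N$. None of these exponents involves $\delta$. ∎

### Consequences of symplecticity

Write $a=a_N$, $p=p_N$ and $b(\xi)=\langle\xi\rangle^{-2s}\mathbf 1_{|\xi|>K}$. Then $ab=p$ and $\|a\|_\infty\|b\|_\infty\lesssim\kappa$. Put
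$$\Xi=b^{1/2}(U^*aU-a)b^{1/2}.$$

**Lemma 12.** *Up to deterministic errors $O(N^{-\infty})$,*
$$\|\Xi\|_{HS}\lesssim\kappa\mathcal D^{1/2},\qquad\|aUb-p\widetilde U\|_{HS}\lesssim\mathcal D^{1/2},\qquad|\operatorname{Tr}\Xi|\lesssim\mathcal D.$$

*Proof.* We also regard radial symbols as functions of $\ell=|\xi|^2$, and derivatives refer to this variable. On $[N^2/16,16N^2]$,
$$|a^{(j)}|\lesssim N^{2s-2j},\qquad|b^{(j)}|\lesssim N^{-2s-2j}\qquad(j=0,1).\tag{4.2}$$
Each coefficient that we estimate below is polynomially bounded in $N$. It vanishes when $|\xi|,|\eta|$ are both at most $N/2$, or both at least $2N$. By (4.1), we may therefore restrict the sums to $N/4\le|\xi|,|\eta|\le4N$.

By (3.1), $U^*aU-a=U^*(aU-\widetilde Ua)$. The operator $aU-\widetilde Ua$ has entries
$$\big((a(\xi)-a(\eta))\alpha,\ (a(\xi)+a(\eta))\beta\big).$$
By (4.2), its Hilbert–Schmidt norm is $\lesssim N^{2s}\mathcal D^{1/2}$. This proves the first bound.

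The operator $aUb-p\widetilde U$ has entries
$$\big(a(\xi)(b(\eta)-b(\xi))\alpha,\ a(\xi)(b(\eta)+b(\xi))\beta\big).$$
So (4.2) gives the second bound.

For the trace, we have
$$\tfrac12\operatorname{Tr}\Xi=\sum_{\xi,\eta}a(\xi)b(\eta)(|\alpha|^2+|\beta|^2)-\sum_\xi a(\xi)b(\xi).$$
Put $\psi(\ell)=-\int_\ell^\infty ab'$. This function is bounded, constant for $\ell\le N^2/4$, and zero for $\ell\ge4N^2$. The two identities in (3.2) give
$$\sum_{\xi,\eta}(\psi(\eta)-\psi(\xi))(|\alpha|^2-|\beta|^2)=0.$$
Using (3.2) once more,
$$\tfrac12\operatorname{Tr}\Xi=\sum_{\xi,\eta}\Big[a(\xi)\big(b(\eta)-b(\xi)\big)-\big(\psi(\eta)-\psi(\xi)\big)\Big](|\alpha|^2-|\beta|^2)+2\sum_{\xi,\eta}a(\xi)b(\eta)|\beta|^2.$$
Now restrict to $N/4\le|\xi|,|\eta|\le4N$. There $a(\xi)b(\eta)\lesssim1$, and the bracket equals
$$\int_{|\xi|^2}^{|\eta|^2}\big(a(|\xi|^2)-a(\ell)\big)b'(\ell)\,d\ell=O\big(N^{-4}(|\xi|^2-|\eta|^2)^2\big).$$
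This proves the third bound. ∎

### Proof of Proposition 10

Condition on $\varphi=\Pi_Ku_0$. Then $u_0=\varphi+b^{1/2}w$, where $w$ is a standard Gaussian vector in $\mathcal E$, and $U$ is deterministic. Put
$$z=u(T)-Ub^{1/2}w,\qquad h=b^{1/2}U^*az.$$
Since $a\varphi=0$,
$$2Q_N^M=(\Xi w,w)+2(w,h)+(az,z).\tag{4.3}$$
We have $\nabla_wz=Rb^{1/2}$ and $\mathbb E_Kz=\mathbb E_Ku(T)$. Set
$$\mathcal R=\mathbb E_K\|\Pi_{2N}R\|^2_{HS},\qquad\mathcal M=\|a^{1/2}\mathbb E_Ku(T)\|_2^2.$$
By (2.9), $\mathbb E[\mathbf 1_\Lambda\mathcal M]$ is negligible. We estimate the three terms of (4.3), omitting deterministic errors $O(N^{-\infty})$.

*First term.* By Lemma 12,
$$\mathbb E_K|(\Xi w,w)|\le|\operatorname{Tr}\Xi|+\sqrt2\,\|\Xi\|_{HS}\lesssim\mathcal D+\kappa\mathcal D^{1/2}.$$

*Third term.* By (G2), $\mathbb E_K(az,z)\lesssim\mathcal M+\kappa\mathcal R$.

*Second term.* We have $\|h\|_2^2\lesssim\kappa\,(az,z)$ and $\nabla_wh=b^{1/2}U^*aRb^{1/2}$. By (G3),
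$$\mathbb E_K|(w,h)-\operatorname{div}h|^2\lesssim\kappa\mathcal M+\kappa^2\mathcal R.$$
It remains to bound
$$\operatorname{div}h=\langle aUb,R\rangle_{HS}=\langle aUb-p\widetilde U,\Pi_{2N}R\rangle_{HS}+\langle p\widetilde U,R\rangle_{HS}.$$
The bilinear form $(X,X')\mapsto\langle p\widetilde X,X'\rangle_{HS}$ equals $2\operatorname{Re}\sum p(\xi)(\alpha_X\bar\alpha_{X'}-\beta_X\bar\beta_{X'})$, so it is symmetric. By (3.1), it takes the same value $\operatorname{Tr}p$ at $(U,U)$ and at $(J,J)$. Expanding $J=U+R$ gives
$$2\langle p\widetilde U,R\rangle_{HS}=-\langle p\widetilde R,R\rangle_{HS}.$$
Together with Lemma 12, this yields $|\operatorname{div}h|\lesssim\mathcal D+\|\Pi_{2N}R\|_{HS}^2$.

The event $\Lambda$ depends only on $\varphi$. So these estimates, Lemma 11 and Cauchy–Schwarz give
$$\mathbb E[\mathbf 1_\Lambda|Q_N^M|]\lesssim\kappa^{3/2}N^{-c_0/2}\lesssim N^{3s\delta-c_0/2}.$$
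Choose $\delta$ with $3s\delta\le c_0/4$. Markov's inequality and (2.7) prove the proposition with $c=c_0/8$. ∎

## 5. Proof of Theorem 1

The symmetry $u(t)\mapsto\overline{u(-t)}$ preserves the equation and $\mu_s$. So estimates for positive times also hold for negative times.

If $f$ is compactly supported, then $F$ is Lipschitz on $L^2$, and (1.1) has a global flow of homeomorphisms of $L^2$. By Gronwall's inequality, for every $u_0\in L^2$,
$$u^M:=\Phi^M_\cdot(\Pi_Mu_0)\longrightarrow u\quad\text{in }C([0,T];L^2).\tag{5.1}$$

For general $f$, let $\mathcal X_{T,A}$ be the set of data that have a solution bounded by $A$ on $[0,T]$. Cutting $f$ off outside $[0,A^2]$ changes neither this set nor the flow on it. Hence $\mathcal X_{T,A}$ is closed in $L^2$ and $\Phi_T$ is continuous on it. Thus $\mathcal X_T=\bigcup_{A\in\mathbb N}\mathcal X_{T,A}$ is Borel, and $\Phi_T$ is a Borel isomorphism onto $\mathcal X_{-T}$.

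We view the events of Section 2 as events for $\Pi_Mu_0$, and mark them with a superscript $M$.

**Part (a).** Let $\varepsilon>0$. Since $s>d/2$, the datum is almost surely bounded. Choose $A$ with $\mu_s(\|u_0\|_\infty\le A)\ge1-\varepsilon$. Put $B=C_0A+2$, and cut $f$ off outside $[0,(B+1)^2]$. Fix $K\ge K_0(B)$ such that $\mu_s(G_K^M)\ge1-\varepsilon$ for all $M$ and all $T\le1$.

If $\|u_0\|_\infty\le A$ and $M\ge2K^+$, the equation gives
$$\|S_{K^+}u^M(t)\|_\infty\le C_0A+C_KAt.$$
For $T$ small, this is at most $B-1$ on $[0,T]$. By Lemma 6, $|u^M|\le B+1$ on $[0,T]\times\mathbb T^d$ with probability at least $1-2\varepsilon$. The set where this holds for infinitely many $M$ also has measure at least $1-2\varepsilon$. By (5.1), that set is contained in $\mathcal X_{T,B+1}$.

**Part (b).** Fix $T>0$ and $A\ge1$. Cut $f$ off outside $[0,A^2]$, and put $B=C_0A+2$.

*Step 1: the Galerkin solutions are bounded.* Fix $K\ge K_0(B)$. If $u_0\in\mathcal X_{T,A}$, then (5.1) gives $\sup_t\|S_{K^+}u^M(t)\|_\infty\le B-1$ for all large $M$. By Lemmas 6 and 4,
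$$\limsup_{M\to\infty}\mu_s(\mathcal X_{T,A}\setminus\Omega^M_{B+1})\le\sup_M\mu_s\big((G_K^M)^c\big)=O(K^{-\infty}).$$
Since $K$ is arbitrary, $\varepsilon_M:=\mu_s(\mathcal X_{T,A}\setminus\Omega^M_{B+1})$ tends to $0$.

*Step 2: the flux converges in probability.* By Proposition 10,
$$\mu_s\big(\mathcal X_{T,A}\cap\{|Q_N^M|>N^{-c}\text{ for some }N\ge N_0\}\big)\le\varepsilon_M+CN_0^{-c}.$$
For each $N$, (5.1) shows that $Q_N^M\to Q_{T,N}$ pointwise on $\mathcal X_{T,A}$. By Fatou's lemma, the same bound holds for $Q_{T,N}$, without $\varepsilon_M$. Therefore $\sum_NQ_{T,N}$ converges absolutely almost everywhere on $\mathcal X_{T,A}$. The two tail bounds also show that
$$Q^M:=\sum_NQ_N^M=\tfrac12\big(\|u^M(T)\|_{H^s}^2-\|\Pi_Mu_0\|_{H^s}^2\big)\longrightarrow Q_T$$
in measure on $\mathcal X_{T,A}$.

*Step 3: an inequality.* The measure $(\Pi_M)_*\mu_s$ has Lebesgue density proportional to $e^{-\|v\|_{H^s}^2/2}$. By Liouville's theorem, $\Phi_T^M$ preserves Lebesgue measure. Hence, for bounded continuous $\zeta\ge0$ on $L^2$,
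$$\int\zeta(u^M(T))\,e^{-Q^M}d\mu_s=\int\zeta(\Pi_Mu_0)\,d\mu_s.$$
This is the finite-dimensional formula of [DT].

Restrict the left side to $\mathcal X_{T,A}$, and apply Fatou's lemma along a subsequence on which $Q^M$ converges almost everywhere. Then let $A\to\infty$. For the original nonlinearity we obtain
$$\int_{\mathcal X_T}\zeta\circ\Phi_T\,e^{-Q_T}d\mu_s\le\int\zeta\,d\mu_s.$$
This is an inequality between finite Borel measures, so it extends to all Borel $\zeta\ge0$. Replace $\zeta$ by $\zeta\mathbf 1_{\mathcal X_{-T}}$ and use time reversal. For every $t$ we get
$$\int_{\mathcal X_t}\zeta\circ\Phi_t\,e^{-Q_t}d\mu_s\le\int_{\mathcal X_{-t}}\zeta\,d\mu_s.\tag{5.2}$$

*Step 4: equality.* Set $Q_t=0$ wherever its series does not converge absolutely. By (1.2), $Q_t\circ\Phi_{-t}=-Q_{-t}$ everywhere on $\mathcal X_{-t}$. Apply (5.2) at time $-t$ to the function $(\zeta\circ\Phi_t)e^{-Q_t}$ on $\mathcal X_t$. The result is the reverse of (5.2). So equality holds, and $\zeta=\mathbf 1_{\Phi_t(S)}$ gives (1.3). ∎

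## 6. Proof of Theorem 2

We use the standard subcritical local theory, in the following form.

**Local theory** ([B], with the Strichartz estimates of [B, BD]). *Let $r>\max(0,\frac d2-\frac1m)$. There is $b>1/2$ with the following property. For each $\varrho\ge1$ there is $T_\varrho>0$ such that, for $\|u_0\|_{H^r}<2\varrho$, the Duhamel map is a contraction on a fixed ball of the Bourgain space $X^{r,b}([-T_\varrho,T_\varrho])$, uniformly in $u_0$.*

The Duhamel map is a continuous polynomial in $(u_0,u)$. By the implicit function theorem, the solution is therefore a smooth function of $u_0$ on this ball of data, with values in $C([-T_\varrho,T_\varrho];H^r)$. Each of its derivatives is bounded. By uniqueness, it commutes with translations. Since $b>1/2$ and $r>0$, the solutions are uniformly Hölder continuous in time with values in $L^2$.

**Step 1: short times.** For $|t|\le T_\varrho$, put
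$$\Psi_t(u_0)=\chi\big(\|u_0\|_{H^r}^2/\varrho^2\big)\,u(t),$$
extended by zero. This map $H^r\to H^r$ is smooth, has bounded derivatives, and commutes with translations.

Let $u_0$ have law $\mu_s$, and let $K\sim N^{1-\delta}$. For $\varphi\in\Pi_KL^2$, put $\mathfrak m(\varphi)=\mathbb E\,\Psi_t(\varphi+(1-\Pi_K)u_0)$. This map has bounded derivatives, uniformly in $K$ and $t$, and it vanishes for $\|\varphi\|_{H^r}\ge2\varrho$.

Differentiate the identity $\tau_y\mathfrak m(\varphi)=\mathfrak m(\tau_y\varphi)$ $n$ times in $y$. This gives $\|\nabla^n\mathfrak m(\varphi)\|_{H^r}\lesssim K^n$. Hence, for every $n$,
$$\|p_N\mathbb E_K\Psi_t(u_0)\|_\infty\lesssim N^{d/2}(K/N)^n.$$

As a function of the Gaussians with frequencies above $K$, the value $p_N\Psi_t(u_0)(x)$ has Lipschitz constant $O(N^{d/2-r}K^{r-s})$. For $\delta$ small, this is $O(N^{-2\nu'})$ with some $\nu'>0$. Inequality (G1) does not depend on the dimension, so it applies by finite-dimensional approximation. We get
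$$\mu_s\big(|p_N\Psi_t(u_0)(x)|>N^{-\nu'}\big)\lesssim e^{-cN^{2\nu'}}.$$

The function $p_N\Psi_t(u_0)(x)$ is Hölder continuous in $(t,x)$, with a deterministic constant $O(N^C)$. Take a union bound over a net of polynomial size, and apply the Borel–Cantelli lemma. Almost surely, $\|p_N\Psi_t(u_0)\|_{L^\infty_{t,x}}\le2N^{-\nu'}$ for all large $N$. Summing over $N$ shows that $\Psi_t(u_0)(x)$ is almost surely bounded in $(t,x)$.

We conclude that there is a Borel null set $\mathcal N$ with the following property. If $u_0\in H^r\setminus\mathcal N$ and $\varrho\ge\|u_0\|_{H^r}$ is a positive integer, then the solution is bounded on $[-T_\varrho,T_\varrho]$.

**Step 2: iteration.** By Theorem 1(b), the set $\{u_0\in\mathcal X_t:\Phi_tu_0\in\mathcal N\}$ is null for each $t$. Let $u_0\in H^r$ lie outside $\mathcal N$ and outside these sets for all rational $t$.

Let $[0,t_1]$ be contained in the lifespan of $u_0$. Choose a positive integer $\varrho\ge\sup_{[0,t_1]}\|u(t)\|_{H^r}$ and a rational $t_0\in(0,T_\varrho]$. By Step 1, $u$ is bounded on $[0,t_0]$. Suppose $u$ is bounded on $[0,jt_0]$, with $jt_0\le t_1$. Then $u_0\in\mathcal X_{jt_0}$ and $u(jt_0)=\Phi_{jt_0}u_0\notin\mathcal N$. So $u$ is bounded on $[0,(j+1)t_0]$. By induction, $u$ is bounded on $[0,t_1]$. Negative times are treated in the same way.

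If the equation is globally well posed in $H^r$, it follows that $\mu_s(\mathcal X_t)=1$ for every $t$. Theorem 1(b) then gives $(\Phi_t)_*\mu_s=e^{-Q_{-t}}\mu_s$, with a density that is positive almost everywhere. This proves Theorem 2 and Corollary 3. ∎
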